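\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local rigidity in finite volume]
{Local rigidity of higher rank actions on homogeneous spaces of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove smooth local rigidity of higher rank partially hyperbolic translation
actions on $G/\Gamma$, where $G$ is semisimple and the lattice $\Gamma$ need not
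be cocompact. The theorem covers the diagonal action on
$SL(n,\RR)/SL(n,\ZZ)$, $n\geq3$, and actions in products of rank-one groups, such
as those on Hilbert modular quotients. In the presence of cusps the conjugacy is
in general at unbounded distance from the identity. We deduce local rigidity on
these spaces for actions of higher rank semisimple groups, of their cocompact
lattices, and of $SL(n,\ZZ)$, $n\geq5$. The proof replaces the KAM iteration by
a single $L^2$ estimate on a compact set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and results}
Linearizing the conjugacy problem for a translation action on $G/\Gamma$ gives one
twisted cohomological equation for each eigenvalue of the adjoint action. Z.~J.~Wang
\cite{W1} solved these equations over the geodesic flow, with tame estimates. The
goal was local rigidity of partially hyperbolic actions in products of rank-one
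groups, the model case being the action of
\begin{equation}\label{eq:model}
\big\{\big(\operatorname{diag}(e^t,e^{-t}),\ \operatorname{diag}(e^s,e^{-s}),\
\operatorname{diag}(e^s,e^{-s})\big): t,s\in\RR\big\}
\end{equation}
on $SL(2,\RR)^3/\Gamma$.

The estimates of \cite{W1} need only a spectral gap, so they hold for every lattice.
The rigidity theorems are more restrictive: to our knowledge, all of them assume
that the quotient is compact. This excludes the most familiar examples, namely the
space of lattices $SL(n,\RR)/SL(n,\ZZ)$ and the quotients
$SL(2,\RR)^d/SL(2,\mathcal O_F)$ for totally real fields $F$ of degree $d$.

In this paper we prove local rigidity for all lattices (Theorem \ref{th:1}). The
center of the action is arbitrary, Jordan blocks and rank-one simple factors are
allowed, and only two derivatives of the perturbation enter the smallness condition.
As a consequence we obtain local rigidity in finite volume for actions of
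semisimple groups and lattices (Theorem \ref{th:2}).

The cusps change the answer. There are uniformly small perturbations for which every
conjugacy is at unbounded distance from the identity (Proposition \ref{po:sharp}).
Hence no scheme that converges in uniform norms can prove the theorem.

\subsection{History and method}
On compact quotients, Katok and Spatzier \cite{KS97} proved local rigidity of higher
rank Anosov actions. For partially hyperbolic actions Damjanovi\'c and Katok
introduced two methods. The first is a KAM scheme \cite{DK1}, developed for
semisimple quotients by Wang \cite{W2,W3}. The second is geometric \cite{DK2} and was
brought to a general form by Vinhage and Wang \cite{VW}. It shows that paths along
stable foliations close up, using algebraic relations among root groups which are
absent in examples such as \eqref{eq:model}. For affine actions of higher rank groups
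and lattices on compact spaces, the general theorem is due to Fisher and Margulis
\cite{FM}.

We start as in \cite{DK2,VW}. The stable holonomies of a perturbation define an
action of the amalgam of the stable subgroups, and the obstruction to rigidity is the
failure of the relations of $G$ to hold in this action. We measure this failure by an
$L^2$ norm $\delta$ over a fixed compact set, and prove that $\delta=o(\delta)$ as the
perturbation tends to zero. There are three steps.

First, the argument of Thurston's stability theorem \cite{Thu} gives coordinates on the
center leaves in which all holonomies are within $O(\delta)$ of the identity. Second,
a relation between two opposite root groups commutes with all the other root groups.
These generate a group with a spectral gap, so the obstruction is constant up to
$o(\delta)$. Commuting subgroups are used in a similar way by Shalom \cite{Sha}, and
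the inequality we need is a local spectral gap in the sense of \cite{BIS}. Third, a
constant obstruction is an approximate central extension of $G$, and it must be
trivial.

None of these steps loses derivatives or sees the cusps. Exact commutation then carries
the relations from the compact set to the whole space. Smoothness of the conjugacy
comes from normal forms, as in \cite{KS97}, except that we use density of orbits in
place of isometric returns.

\section{Statement of results}

\subsection{Translation actions and their perturbations}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors.
Let $\Gamma$ be a lattice, $X=G/\Gamma$ and $x_0=e\Gamma$. We use a right-invariant
Riemannian metric on $G$ for which the simple factors are orthogonal, and write
$\abs g=d(g,e)$. Derivatives are taken along right-invariant vector fields, and $X$
carries the Haar probability measure. The \emph{irreducible factors} of $G$ are the
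connected normal subgroups $G_j$, with $G=\prod G_j$ an almost direct product, such
that $\Gamma\cap G_j$ is an irreducible lattice in $G_j$.

Let $\Lambda$ be a compactly presented Lie group, possibly discrete, with a compact
generating neighborhood $\Lambda_0$ of the identity. A continuous homomorphism
$\alpha:\Lambda\to G$ defines an action on $X$ by left translations. An
\emph{$(M,\epsilon)$-perturbation} of $\alpha$ is a $C^\infty$ action $\beta$ of
$\Lambda$ on $X$ such that
\[
\beta(a)x=\exp(f_a(x))\,\alpha(a)x,\qquad
\norm{f_a}_{C^1}\leq\epsilon,\quad \norm{f_a}_{C^2}\leq M\qquad(a\in\Lambda_0),
\]
where $f_a:X\to\fg$ and $\sup_{a\in\Lambda_0}\norm{f_a}_{C^r}<\infty$ for every $r$.
For small $\epsilon$ the same formula defines an action on $G$ commuting with
$\Gamma$. Indeed, a defining relation of $\Lambda$ lifts to a deck transformation that
moves every point of $G$ very little, and such a transformation is trivial. We denote
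the lifted action by $\beta$ as well.

For $A=\ZZ^k\times\RR^l$ and $\alpha:A\to G$, the moduli of the eigenvalues of
$\Ad\alpha(a)$ are $e^{\chi(a)}$ for finitely many linear functionals $\chi$ on
$\RR^{k+l}$, the \emph{weights}. We assume:
\begin{itemize}
\item[(H1)] every simple factor of $G$ has a nonzero weight;
\item[(H2)] the weights of every irreducible factor span a space of dimension at least two.
\end{itemize}
Thus the action is partially hyperbolic in each simple factor and has no rank-one factor.

\subsection{Statement of the results}

\begin{theorem}\label{th:1}
Let $\alpha:A=\ZZ^k\times\RR^l\to G$ satisfy \textup{(H1)} and \textup{(H2)}. For all
$M,\eta>0$ there is $\epsilon>0$ with the following property. For every
$(M,\epsilon)$-perturbation $\beta$ there are a continuous homomorphism $\rho:A\to G$,
$\eta$-close to $\alpha$ on the generating set, and a $C^\infty$ diffeomorphism $h$ of
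$G$ commuting with $\Gamma$, such that
\[
\beta(a)h(g)=h(\rho(a)g),\qquad
d(h^{-1}(g),g)\leq\eta\big(1+d(g\Gamma,x_0)\big)
\]
for all $a\in A$ and $g\in G$. In particular $\beta$ is $C^\infty$ conjugate on $X$ to
the translation action $\rho$.
\end{theorem}

The theorem applies to \eqref{eq:model} for every irreducible lattice. It also applies
to every connected diagonal subgroup of dimension at least two acting on
$SL(n,\RR)/SL(n,\ZZ)$.

\begin{theorem}\label{th:2}
Let $L$ be a connected semisimple Lie group with finite center and no compact factors.
Let $\alpha:L\to G$ be a homomorphism whose restriction to a maximal connected split
abelian subgroup satisfies \textup{(H1)} and \textup{(H2)}. Let $\Lambda$ be one of the
following:
\begin{enumerate}
\item the group $L$;
\item a cocompact lattice of $L$ all of whose irreducible factors have real rank at least two;
\item $SL(n,\ZZ)$, where $L=SL(n,\RR)$ and $n\geq5$.
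\end{enumerate}
Then for every $M$ there is $\epsilon>0$ such that every $(M,\epsilon)$-perturbation of
$\alpha|_\Lambda$ is $C^\infty$ conjugate to $\alpha|_\Lambda$.
\end{theorem}

\begin{proposition}\label{po:sharp}
Suppose $\Gamma$ is not cocompact and $\alpha$ is the inclusion of a maximal connected
split abelian subgroup. Then $\alpha$ has perturbations, arbitrarily small in every
uniform $C^r$ norm, that are not conjugate to any translation action by a homeomorphism
$h$ of $G$ with $\sup_g d(h(g),g)<\infty$.
\end{proposition}

\begin{remark}
We do not treat perturbations that are $C^1$-small with no control of the second
derivatives. Nor do we treat actions of non-uniform lattices other than those in
Theorem \ref{th:2}(3).
\end{remark}

\section{Preliminaries on lattices and invariant foliations}

We argue with a sequence $\beta=\beta_n$ of $(M,\epsilon_n)$-perturbations of
$\alpha:A\to G$, where $\epsilon_n\to0$. It suffices to prove the conclusion of Theorem
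\ref{th:1} for large $n$. We suppress $n$, and the symbols $o(\cdot)$ and $O(\cdot)$
refer to $n\to\infty$.

\subsection{Weights and walls}\label{sec:walls}
The hyperbolic Jordan components of the $\Ad\alpha(a)$ lie in a split torus. Hence the
set of weights is symmetric, and the zero weight space is the Lie algebra $\fz$ of a
closed connected reductive subgroup $Z$. We write $B_r$ for the $r$-ball about $e$ in
$Z$, and scale the metric so that $\log$ is a chart on $B_4$.

A \emph{coarse weight} $\lambda$ is a class of positively proportional nonzero weights.
It determines a subalgebra $\fg^\lambda$ and a unipotent group $U^\lambda$, normalized
by $Z$ and $\alpha(A)$. By (H1) the $\fg^\lambda$ generate $\fg$. The \emph{chambers}
are the components of the complement of the walls $\ker\lambda$. For a chamber $C$ let
$\Theta_C$ be the set of coarse weights negative on $C$. For $\Theta=\Theta_C$ or
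$\Theta_C\cap\Theta_{C'}$ let $U_\Theta$ be the unipotent group with Lie algebra
$\fg_\Theta=\bigoplus_{\lambda\in\Theta}\fg^\lambda$. Put $U_C=U_{\Theta_C}$.

Given $\lambda$, choose $b\in\ker\lambda$ on no other wall, and let $\Psi_\pm$ be the
set of coarse weights $\chi$ with $\pm\chi(b)>0$. The four chambers that touch $b$ or
$-b$ give the sets $\{\pm\lambda\}\cup\Psi_\pm$. So $\{\lambda\}$, $\Psi_+$ and $\Psi_-$
all have the form $\Theta_C\cap\Theta_{C'}$. Let $R_\lambda$ be the group generated by
$U_{\Psi_+}$ and $U_{\Psi_-}$. It is normalized by $Z$ and $U^{\pm\lambda}$, so it is
normal in $G$. By (H2) it contains a simple factor of every irreducible factor.

\subsection{Spectral gap}
We use the strong spectral gap theorem: for an irreducible lattice, no simple factor
has almost invariant vectors in $L^2_0(G/\Gamma)$. See \cite{KM} for non-uniform lattices
and \cite{KeS} for cocompact ones.

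\begin{lemma}\label{le:gap}
Let $R=R_\lambda$.
\begin{enumerate}
\item Every $R$-orbit is dense in $X$.
\item There are $C>0$ and a compact set $\Omega_0\subset X$ such that each $x\in X$
satisfies $wx\in\Omega_0$ for some $w\in R$ with $\abs w\leq C(1+d(x,x_0))$.
\item For every compact $Q\subset X$ there are compact sets $Q'\subset X$, $S\subset R$
and $C>0$ such that, for every Hilbert space valued $\phi\in L^2_{loc}(X)$,
\[
\inf_{c}\norm{\phi-c}_{L^2(Q)}\leq C\sup_{w\in S}\norm{\phi\circ w-\phi}_{L^2(Q')},
\]
where $c$ runs over the constants.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to the finite index subgroup $\prod(\Gamma\cap G_j)$, we see that $R$ has a
spectral gap on $L^2_0(X)$. So there is a symmetric probability measure $\nu$ on $R$,
with smooth compactly supported density, whose averaging operator $T$ has norm
$\theta<1$ on $L^2_0(X)$.

Let $0\leq\psi\in C_c^\infty(X)$. The functions $T^m\psi$, $m\geq1$, are uniformly
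Lipschitz: derivatives along $R$ fall on the density, and derivatives along the
centralizer of $R$ commute with $T$. A ball of radius $r\leq1$ about $x$ has measure at
least $c\,r^{\dim G}e^{-Cd(x,x_0)}$. Since $\norm{T^m\psi-\int\psi}_2\leq\theta^m\norm\psi_2$,
there is $\theta_1<1$ with
\[
\Big|T^m\psi(x)-\int\psi\Big|\leq C_\psi\,\theta_1^m\,e^{Cd(x,x_0)}.
\]
This gives (1) and (2).

For (3), take $\psi\geq1$ on $Q$ and subtract a constant from $\phi$ so that
$\int\phi\psi=0$. For large $m$ we have $T^m\psi\geq\frac12\int\psi$ on the support of
$\psi$. Therefore
\begin{align*}
\iint\abs{\phi(wx)-\phi(x)}^2\psi(x)\psi(wx)\,d\nu^{*m}(w)\,dx
&=2\int\abs\phi^2\psi\,T^m\psi-2\langle T^m(\phi\psi),\phi\psi\rangle\\
&\geq\Big(\int\psi-2\theta^m\norm\psi_\infty\Big)\int\abs\phi^2\psi .
\end{align*}
Fix $m$ for which the last bracket is positive.
\end{proof}

\subsection{Cohomology}
Let $\hat G$ be the universal cover of $G$ and $\hat\Gamma$ the preimage of $\Gamma$, a
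finitely generated group. We use Margulis's vanishing theorem \cite{Mar} in the form
given by Starkov \cite{Sta}. It says that a lattice in a connected semisimple Lie group
has no first cohomology with finite-dimensional real coefficients, unless it projects to
a lattice in a quotient locally isomorphic to $SO(1,m)$ or $SU(1,m)$. By (H2),
\begin{equation}\label{eq:H1}
\operatorname{Hom}(\hat\Gamma,\RR)=0 .
\end{equation}

\begin{lemma}\label{le:H2}
For every compact $Q\subset\hat G$ there are a compact $Q'\subset\hat G$ and $C>0$ such
that every locally bounded Borel function $\omega:\hat G^2\to\RR$ satisfies
\[
\inf_c\ \sup_{Q^2}\abs{\omega-dc}\leq C\sup_{Q'^3}\abs{d\omega}.
\]
Here $c$ runs over Borel functions on $\hat G$, and $d$ is the group coboundary.
\end{lemma}

\begin{proof}
Locally bounded Borel cochains form a complex of Fr\'echet spaces. Convolution in each
homogeneous variable is chain homotopic to the identity, so this complex computes the
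continuous cohomology of $\hat G$. By van Est's theorem \cite{BW} that cohomology is
finite-dimensional. It vanishes in degree two, because $\hat G$ is semisimple and simply
connected. Thus $d$ has closed range on $2$-cochains, and its kernel consists of the
coboundaries. Now apply the open mapping theorem.
\end{proof}

\subsection{Invariant foliations}\label{sec:fol}
We use the stable manifold theorem and the persistence of normally hyperbolic foliations
\cite[\S\S5--7]{HPS}, the $C^1$ regularity of holonomies between center leaves
\cite[Theorem B]{PSW}, and normal forms \cite{GK,Kal}. These results are stated for compact
spaces. Their proofs take place in charts of fixed size along orbits and pseudo-orbits, and
compactness serves only to bound angles, rates and derivatives in these charts. On $G$ such
bounds hold by hypothesis. In the charts $v\mapsto\exp(v)g$ the map $\alpha(a)$ is
$\Ad\alpha(a)$ at every point, and $\beta(a)$ is a $C^1$-small perturbation of it with bounded
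derivatives. So the results apply on $G$, and by uniqueness the objects they produce are
$\Gamma$-invariant.

A family of diffeomorphisms of $Z$ is \emph{near the identity} if, as $n\to\infty$, its members
and their inverses tend to the identity in $C^1$ on compact sets, uniformly in the family.

\begin{proposition}\label{po:fol}
For large $n$ there is a homeomorphism $h_0$ of $G$, commuting with $\Gamma$ and satisfying
$\sup d(h_0(g),g)=o(1)$, with the following properties.
\begin{enumerate}
\item The map $h_0$ sends each coset $Zg$ onto a submanifold $F(g)$, by a $C^1$ diffeomorphism
that is uniformly $o(1)$-close in $C^1$ to the inclusion. For $a$ in a fixed compact set,
$\beta(a)h_0(g)=h_0(z\alpha(a)g)$ with $z\in Z$ and $\abs z=o(1)$.
\item For $\Theta=\Theta_C$ or $\Theta_C\cap\Theta_{C'}$ there is a $\beta$-invariant foliation
$W_\Theta$, with uniformly $C^\infty$ leaves, tangent to a bundle $E_\Theta$ close to
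$\fg_\Theta$. If $y\in F(g)$ and $u\in U_\Theta$, then $W_\Theta(y)$ meets $F(ug)$ in exactly one
point. This point depends continuously on $(u,y)$ and does not depend on $\Theta$. These points
make up the leaf $W_\Theta(y)$.
\item Define $H_u(g):Z\to Z$ by $h_0(H_u(g)(z)\,ug)\in W_\Theta(h_0(zg))$. For $u$ in a compact
set and all $g\in G$, the maps $H_u(g)$ are near the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose finitely many elements of $A$, with at least one in each chamber. We include among them
the elements used in Lemma \ref{le:smooth}. After passing to multiples, each is $2$-normally
hyperbolic and center bunched with respect to the smooth foliation by $Z$-cosets. For one of them,
\cite[\S7]{HPS} gives the leaf conjugacy $h_0$. Each point of $F(g)$ is characterized by its orbit
shadowing a pseudo-orbit with jumps in $Z$ that starts in $Zg$. Commuting maps respect this
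characterization, so (1) holds for all $a$.

Let $a\in C$ be a chosen element and $W_{\Theta_C}$ the strong stable foliation of $\beta(a)$. By (1),
$h_0$ maps local $U_CZ$-cosets onto local center-stable manifolds. Each of these is the product of a
center plaque and a strong stable plaque. This gives (2) locally, at a uniform scale. By (1) again,
$\beta(a)^m$ carries a pair of leaves $F(g),F(ug)$ to a pair $F(g_m),F(u_mg_m)$, where $h_0(g_m)$ is
the image of the given point and $u_m\to e$ exponentially. So the global statement follows by
iteration.

Let $a'\in C'$ be a chosen element and $\Theta=\Theta_C\cap\Theta_{C'}$. Along the leaves of
$W_{\Theta_C}$ the map $\beta(a')$ is uniformly hyperbolic. Let $W_\Theta$ consist of its stable
manifolds inside these leaves. They are contracted at the strong stable rate, so they also lie in
the leaves of $W_{\Theta_{C'}}$. For $u\in U_C$, the point $W_{\Theta_C}(y)\cap F(ug)$ is asymptotic to
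$y$ inside the leaf under $\beta(a')$ exactly when $u\in U_\Theta$. This proves (2).

By \cite{PSW} the holonomy from $y$ to $y'$ between center leaves is $C^1$. Its derivative is the
limit of $(D_{y'}\beta(a)^m|_{TF})^{-1}D_y\beta(a)^m|_{TF}$, with nearby fibers identified. The $C^2$
bound makes the convergence uniform in $n$. As $n\to\infty$, each term tends to the corresponding term
for $\alpha$. For $\alpha$ the holonomy is $zg\mapsto zug$, which is the identity in the coordinate
$z$. This proves (3).
\end{proof}

We also record the normal form theorem \cite{GK,Kal}. Let $a$ contract $\fg_\Theta$ and take distinct
values on distinct weights. For large $n$, $E_\Theta$ splits into invariant subbundles close to the
weight spaces. Give the coordinates on the subbundle of weight $\chi$ the degree $\abs{\chi(a)}$. A
polynomial map is \emph{sub-resonant} if each component has degree at most that of the corresponding
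coordinate; constant terms are allowed. Then there is a continuous family of $C^\infty$ diffeomorphisms
\begin{equation}\label{eq:NF}
N_y:W_\Theta(y)\to E_\Theta(y),\qquad N_y(y)=0,
\end{equation}
in which $\beta(a)$ is sub-resonant. So are all the maps $\beta(a')$, and the transitions
$N_{y'}N_y^{-1}$ for $y'\in W_\Theta(y)$. A family in which $\beta(a)$ is sub-resonant is unique up to
sub-resonant maps.

\section{The basic holonomies}

\subsection{The amalgam of the stable subgroups}\label{sec:amalgam}
Let $\GG$ be the amalgam of the groups $U_C$ along their intersections. A \emph{letter} is an element
of some $U^\lambda$. A subset of $\GG$ is \emph{bounded} if its elements are words of bounded length
whose letters lie in a compact set. There is a surjection $w\mapsto\bar w$ from $\GG$ to $\hat G$. We call
the elements of its kernel $K$ \emph{relators}. The groups $Z$ and $\alpha(A)$ act on $\GG$ by conjugating
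the letters, and they preserve $K$.

Let $K_\lambda$ consist of the relators that are words in $U^{\lambda}$ and $U^{-\lambda}$. The groups
$U^{\pm\lambda}$ normalize $U_{\Psi_+}$ and $U_{\Psi_-}$ inside the groups $U_C$. So a word $w$ in
$U^{\pm\lambda}$ acts on these two subgroups of $\GG$ exactly as $\bar w$ does. In particular,
\begin{equation}\label{eq:comm}
K_\lambda\text{ commutes with }U^\chi\text{ for all }\chi\neq\pm\lambda .
\end{equation}

Since the $\fg^\lambda$ generate $\fg$, a suitable product map
$U^{\lambda_1}\times\dots\times U^{\lambda_{m_0}}\to\hat G$ is open at the origin and is a submersion at
some point. This gives two sections of $w\mapsto\bar w$.
\begin{itemize}
\item A Borel section $s:\hat G\to\GG$, bounded on compact sets, with $s(e)=1$. For $x$ near $e$ the word
$s(x)$ has $m_0$ letters, and they tend to $e$ with $x$.
\item A section $s'$ defined near $e$, with $s'(e)=1$, whose values have a fixed number of letters depending
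continuously on $x$.
\end{itemize}

\begin{lemma}\label{le:central}
For every $m$ there are $m'$ and a neighborhood $O$ of $e$ with the following property. Let $u\in O$ be a
letter, and let $k$ be a relator with at most $m$ letters, all in $O$. Then $[u,k]=uku^{-1}k^{-1}$ is a
product of at most $m'$ elements $wk'w^{-1}$ with $k'\in\bigcup_\lambda K_\lambda$. The words $w$ and $k'$ have
at most $m'$ letters, and these tend to $e$ with $u$ and the letters of $k$.
\end{lemma}

\begin{proof}
All letters in this proof are close to $e$, and the number of steps is bounded in terms of $m$. Write
$\equiv$ for equality modulo factors $wk'w^{-1}$ as in the statement. Call a word $\zeta$ \emph{neutral} if it
is a product of words, each of which uses a single pair $U^{\pm\lambda}$ and has image in $Z$. For such $\zeta$
and any letter $v$,
\begin{equation}\label{eq:neutral}
\zeta v\zeta^{-1}\equiv\bar\zeta v\bar\zeta^{-1},
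\end{equation}
where the right side is read as a single letter. Indeed, for a word in $U^{\pm\lambda}$ this is an equality
if $v\in U_{\Psi_\pm}$, and the discrepancy lies in $K_\lambda$ if $v\in U^{\pm\lambda}$.

The space $\fg^{-\lambda}\oplus\fz\oplus\fg^\lambda$ is a subalgebra. So if $x\in U^\lambda$ and
$y\in U^{-\lambda}$, then $xy=y'\zeta x'$ in $\GG$, with $y'\in U^{-\lambda}$, $x'\in U^\lambda$ and $\zeta$
neutral.

Consider normal forms $x\zeta y$, with $x\in U_C$, $y\in U_{-C}$ and $\zeta$ neutral. Let $C'$ be adjacent to
$C$ across $\ker\lambda$, where $\lambda\in\Theta_C$. Factor $x=x_1x_0$ and $y=y_0y_1$, with $x_0\in U^\lambda$,
$y_0\in U^{-\lambda}$, $x_1\in U_C\cap U_{C'}$ and $y_1\in U_{-C}\cap U_{-C'}$. By \eqref{eq:neutral} and the
previous paragraph we can exchange $x_0$ and $y_0$. This converts a normal form for $C$ into one for $C'$,
modulo $\equiv$. To multiply a normal form on the left by a letter of $U^\chi$, we first pass in this way to a
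chamber on which $\chi$ is negative.

It follows that $k\equiv x\zeta y$. As $\bar k=e$, we get $x=y=e$ and $\bar\zeta=e$. Now \eqref{eq:neutral}
gives $[u,k]\equiv1$.
\end{proof}

Fix $O$ for $m=3m_0$. Call a relator \emph{short} if it has at most $3m_0$ letters, all in $O$. Subdivide the
letters of a relator, fill the resulting loop in the simply connected group $\hat G$ by small triangles, and
label their edges by $s$. This shows:
\begin{equation}\label{eq:fill}
\parbox{0.85\textwidth}{The relators in a bounded set are products of boundedly many conjugates of short
relators by elements of a bounded set.}
\end{equation}

\subsection{The action on center leaves}
Let $Y=G\times Z$, and think of $(g,z)$ as the point $h_0(zg)$ of the leaf $F(g)$. Everything below is
$\Gamma$-invariant in $g$, so it also makes sense on $X\times Z$. We have three actions on $Y$.
\begin{itemize}
\item By Proposition \ref{po:fol}(2), the maps $u(g,z)=(ug,H_u(g)z)$ define an action of $\GG$. We write it as
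$w(g,z)=(\bar wg,H_w(g)z)$. For bounded $w$ and all $g$, the maps $H_w(g)$ are near the identity.
\item The group $Z$ acts by $\zeta(g,z)=(\zeta g,z\zeta^{-1})$. This only relabels the points of the leaves. It
preserves Haar measure and is isometric on the fibers.
\item An element $a\in A$ acts by $\hat a(g,z)=(\alpha(a)g,z')$, where $h_0(z'\alpha(a)g)=\beta(a)h_0(zg)$. For
fixed $a$, the fiber maps are $o(1)$-close in $C^1$, on compact sets, to $z\mapsto\alpha(a)z\alpha(a)^{-1}$.
\end{itemize}
The maps $\zeta$ and $\hat a$ normalize the action of $\GG$. They induce on it conjugation of the letters by
$\zeta$ and by $\alpha(a)$ respectively.

\begin{lemma}\label{le:return}
There is a closed ball $\Omega\subset X$ about $x_0$, of measure greater than $\frac12$ and independent of $n$,
with the following property. For every $\lambda$ and $g\in G$ there are a word $w$ in $U_{\Psi_+}$ and
$U_{\Psi_-}$ and an element $\zeta\in Z$ such that
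\[
\zeta w(g,e)=(g',e),\qquad g'\Gamma\in\operatorname{int}\Omega,\qquad
\abs\zeta\leq o(1)\big(1+d(g\Gamma,x_0)\big).
\]
\end{lemma}

\begin{proof}
Put $d=d(g\Gamma,x_0)$, and take $r\in R_\lambda$ with $rg\Gamma\in\Omega_0$ and $\abs r\leq C(1+d)$. Here we use
the length metric of $R_\lambda$. Choose $v\in R_\lambda$ with $\abs v\leq1$ and $\abs{rv^{-1}}=\max(\abs r-1,0)$.
It is the image of a bounded word in $U_{\Psi_\pm}$. This word sends $(g,e)$ to $(vg,\zeta_1)$ with
$\abs{\zeta_1}=o(1)$, and then $\zeta_1$ sends this point to $(\zeta_1vg,e)$.

Replace $g$ by $\zeta_1vg$ and $r$ by $\zeta_1rv^{-1}\zeta_1^{-1}$. The target $rg$ becomes $\zeta_1rg$.
Conjugation by $\zeta_1$ acts on $R_\lambda$ as conjugation by its $R_\lambda$-component. So $\abs r$ drops by at
least $1-o(1)$, or $r$ becomes trivial. After at most $2\abs r+1$ steps we reach the target, which has by then
moved by $o(1)(1+d)$.

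The new point is therefore at distance at most $C_1+o(1)(1+d)$ from $x_0$, where $C_1$ depends only on
$\Omega_0$. Repeat the construction until this distance is at most $2C_1+2$. The distances decrease
geometrically, so the displacements add up to $o(1)(1+d)$. Since $Z$ normalizes $U_{\Psi_\pm}$, the total
transformation has the form $\zeta w$.
\end{proof}

\section{Obstructions and their vanishing}

The aim of this section is the following result. An \emph{invariant section} is a continuous
$\Gamma$-invariant map $\sigma:G\to Z$ whose graph is $\GG$-invariant.

\begin{proposition}\label{po:flat}
For large $n$, every relator acts trivially on $Y$, and there is an invariant section $\sigma$ with
$\sigma(e)=e$.
\end{proposition}

\subsection{The size of the obstruction}
For a relator $k$ and a compact set $Q\subset X\times Z$ put
\[
\norm k_Q=\Big(\int_Q d(H_k(x)z,z)^2\,dx\,dz\Big)^{1/2}.
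\]
Maps near the identity have Lipschitz constants and Jacobians close to $1$. So for bounded $k,k',w$,
\begin{equation}\label{eq:norms}
\norm{kk'}_Q\leq2\norm k_{Q^+}+\norm{k'}_Q,\qquad
\norm{w^{-1}kw}_Q\leq2\norm k_{\bar wQ^+},
\end{equation}
where $Q^+$ is any fixed thickening of $Q$ in the $Z$ direction. Also
$\norm{\zeta k\zeta^{-1}}_{\zeta Q}=\norm k_Q$ for $\zeta\in Z$.

Let $\mathcal K$ be the bounded set that consists of the short relators and of the relators $k'$ produced from
them by Lemma \ref{le:central}. Define
\[
\delta=\sup_{k\in\mathcal K}\norm k_{\Omega\times B_1}.
\]
From now on, all estimates are uniform over any fixed bounded set of words.

\begin{lemma}\label{le:Odelta}
For every compact $Q$ and bounded relators $k$ we have $\norm k_Q=O(\delta)$.
\end{lemma}

\begin{proof}
We first take $Q=Q_0\times B_r$, where $Q_0\subset X$ is an arbitrary compact set and $r<1$. By Lemma
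\ref{le:gap}(1), $Q_0$ is covered by finitely many sets $\bar w^{-1}\Omega$, where each $w$ is a word in
$U_{\Psi_\pm}$. By \eqref{eq:comm} and \eqref{eq:norms}, the claim follows for $k\in\mathcal K\cap K_\lambda$.

By Lemma \ref{le:central} it then holds for $[u,k]$, where $k$ is short and $u\in O$. Hence it holds for
$[w,k]$, for any fixed word $w$. Using the same covering, we get the claim for all short $k$, and by
\eqref{eq:fill} for all bounded relators.

Finally, any compact subset of $X\times Z$ is covered by finitely many $Z$-translates of such sets $Q$.
\end{proof}

\subsection{Choice of coordinates on the center leaves}
For two families $\phi,\phi'$ near the identity, write $\phi\approx\phi'$ if $d(\phi(z),\phi'(z))$ has $L^2$ norm
$O(\delta)$ on each compact set of the variables, including $z$. This relation is transitive, and it is
compatible with composition and inversion. Fix a compact neighborhood $P$ of $e$ in $\hat G$.

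\begin{lemma}\label{le:gauge}
There is a Borel family of diffeomorphisms $\Phi(x,p)$ of $Z$, for $x\in X$ and $p\in P$, which is near the
identity for $x$ in compact sets and satisfies
\[
H'_w(x,p):=\Phi(\bar wx,p)\,H_w(x)\,\Phi(x,p)^{-1}\approx\id
\]
for bounded $w$. The variables here are $x$, $p$ and $z$.
\end{lemma}

\begin{proof}
For $g\in\hat G$ let $\Phi(g,p)=H_{s(pg^{-1})}(g)$, the transport from $g$ to $p$. Then
$\Phi(\bar wg,p)H_w(g)=\Phi(g,p)H_k(g)$, for a bounded relator $k$ that depends only on $w$ and $pg^{-1}$. By
Lemma \ref{le:Odelta} and Fubini's theorem,
\begin{equation}\label{eq:triangle}
\Phi(\bar wg,p)H_w(g)\approx\Phi(g,p).
\end{equation}

For $\gamma\in\hat\Gamma$ let $M_\gamma(g,p)=\Phi(g\gamma,p)\Phi(g,p)^{-1}$. Since $H_w(g\gamma)=H_w(g)$,
\eqref{eq:triangle} gives $M_\gamma(\bar wg,p)\approx M_\gamma(g,p)$. Take $w=s(g'g^{-1})$ and integrate over
$g'g^{-1}$. We obtain $M_\gamma(g',p)\approx M_\gamma(g,p)$ in the variables $g,g',p,z$. Comparing both
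$g\gamma$ and $g$ with $g'$, we conclude that
\[
M_{\gamma\gamma'}(g,p)=M_{\gamma'}(g\gamma,p)M_\gamma(g,p)\approx M_{\gamma'}(g,p)M_\gamma(g,p).
\]

In a chart of $Z$, maps $\phi,\psi$ near the identity satisfy, pointwise,
\begin{equation}\label{eq:thurston}
\phi\psi-\id=(\phi-\id)+(\psi-\id)+o(1)\abs{\psi-\id}.
\end{equation}
Fix a compact set of the variables $(g,p,z)$ with $z$ in the chart. Let $v(\gamma)=M_\gamma-\id$, and let $V$ be
the largest $L^2$ norm of $v(\gamma)$ over a finite symmetric generating set. For each relation among the
generators, \eqref{eq:thurston} shows that the corresponding sum of the $v(\gamma)$ is $O(\delta)+o(V)$. By
\eqref{eq:H1}, finitely many of these linear equations have only the zero solution. Hence
$V=O(\delta)+o(V)$, that is, $V=O(\delta)$. So
\begin{equation}\label{eq:mono}
\Phi(g\gamma,p)\approx\Phi(g,p)\qquad\text{for each }\gamma\in\hat\Gamma .
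\end{equation}

Now define $\Phi$ on $X$ by means of a Borel section $X\to\hat G$ that is bounded on compact sets. For bounded
$w$ and $x$ in a compact set only finitely many $\gamma$ occur. So \eqref{eq:triangle} and \eqref{eq:mono} give the
claim.
\end{proof}

\subsection{The linearized equation}
Let $\mathcal H=L^2(P\times B_3,\fz)$. Using the chart $\log$, put $f_w(x)=H'_w(x,\cdot)-\id\in\mathcal H$. By Lemma
\ref{le:gauge} and \eqref{eq:thurston}, in $L^2(Q,\mathcal H)$ for each compact $Q\subset X$,
\begin{equation}\label{eq:cocycle}
f_w=O(\delta),\qquad f_{w'w}=f_{w'}\circ\bar w+f_w+o(\delta).
\end{equation}
In particular, for relators $k,k'$,
\begin{equation}\label{eq:cocycle2}
f_{kk'}=f_k+f_{k'}+o(\delta),\qquad f_{wkw^{-1}}\circ\bar w=f_k+o(\delta).
\end{equation}
Let $r(k)\in\mathcal H$ be the average of $f_k$ over $\Omega$.

\begin{lemma}\label{le:const}
For bounded relators, $f_k=r(k)+o(\delta)$ on every compact subset of $X$. Consequently
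\begin{equation}\label{eq:r}
r(kk')=r(k)+r(k')+o(\delta),\qquad r(wkw^{-1})=r(k)+o(\delta).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle2}, the property of being constant up to $o(\delta)$ passes to bounded products and bounded
conjugates. If $k\in K_\lambda$, then \eqref{eq:comm} and \eqref{eq:cocycle2} give $f_k\circ g=f_k+o(\delta)$ for $g$
in any compact subset of $R_\lambda$. So $k$ has the property, by Lemma \ref{le:gap}(3).

Let $k$ be short. By Lemma \ref{le:central}, $[u,k]$ has the property for every letter $u\in O$. By
\eqref{eq:cocycle2} this says that $f_k\circ\bar u-f_k$ is constant up to $o(\delta)$. By telescoping, the same is
true for every bounded word in place of $u$, and the constants add up along products. So they cancel for a
commutator. Each compact subset of $G$ consists of bounded products of commutators of bounded elements. Hence
$f_k\circ g=f_k+o(\delta)$ for $g$ in compact sets, and Lemma \ref{le:gap}(3) applies again.

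The general case follows from \eqref{eq:fill}, and \eqref{eq:r} follows from \eqref{eq:cocycle2}.
\end{proof}

\begin{lemma}\label{le:commutators}
If the relator $k$ is a product of boundedly many commutators of bounded words, then $r(k)=o(\delta)$.
\end{lemma}

\begin{proof}
Let $\ell$ be a linear functional of norm one on $\mathcal H$. Put
\[
\omega(x,y)=\ell\,r\big(s(x)s(y)s(xy)^{-1}\big)
\]
on a large fixed compact subset of $\hat G^2$, and $\omega=0$ elsewhere. By \eqref{eq:r}, $d\omega=o(\delta)$ on a
prescribed compact set. By Lemma \ref{le:H2} there is $c_0$ such that
\[
\omega(x,y)=c_0(x)+c_0(y)-c_0(xy)+o(\delta)
\]
on a prescribed compact set. In particular $c_0(e)=o(\delta)$.

Let $c_1(w)=\ell\,r(ws(\bar w)^{-1})+c_0(\bar w)$. By \eqref{eq:r}, $c_1(ww')=c_1(w)+c_1(w')+o(\delta)$ on a
prescribed bounded set of words. So $c_1(k)=o(\delta)$. On the other hand $c_1(k)=\ell\,r(k)+o(\delta)$. All these
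estimates are uniform in $\ell$.
\end{proof}

\begin{lemma}\label{le:zero}
For large $n$ we have $\delta=0$.
\end{lemma}

\begin{proof}
Suppose that $\delta>0$ along a subsequence. For bounded $w$ choose a bounded product of commutators $\kappa(w)\in\GG$
with the same image in $\hat G$, and put $c(w)=r(w\kappa(w)^{-1})$. By Lemma \ref{le:commutators} and \eqref{eq:r},
the following hold up to $o(\delta)$: $c$ does not depend on the choice of $\kappa$, it is additive, and it equals $r$
on relators. There is a constant $C_0$ with $\norm{c(u)}\leq C_0\delta$ for all letters with $\abs u\leq1$. Let
$\norm{\cdot}'$ be the norm of $L^2(P\times B_2,\fz)$. We claim that
\begin{equation}\label{eq:claim}
\norm{c(u)}'=o(\delta)\qquad\text{for letters $u$ in a compact set.}
\end{equation}
By additivity this gives $\norm{r(k)}'=o(\delta)$ for $k\in\mathcal K$. Then Lemma \ref{le:const} gives
$\delta=o(\delta)$, a contradiction.

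To prove \eqref{eq:claim}, let $u\in U^\lambda$ and choose $a\in A$ with $\lambda(a)<0$. Fix a small $\tau>0$ and then
a large integer $m$. Below, $C$ and $\theta>0$ are independent of $\tau$ and $m$. The eigenvalues of $\Ad\alpha(a)$ on
$\fz$ have modulus one, so conjugation by $\alpha(a)^{\pm m}$ on $Z$ has Lipschitz constant at most $e^{\tau m}$. Cover
$B_{5/2}$ by at most $e^{C\tau m}$ balls $V_j$ of radius $\frac12e^{-\tau m}$, with centers $v_j\in B_{5/2}$. Put
$g_j=\alpha(a)^mv_j$.

The transformation $\hat a^mv_j$ maps $\Omega\times V_j$ into $g_j\Omega\times B_1$. It distorts distances and volume in
the fibers by at most $e^{C\tau m}$, and it conjugates a relator $k$ to $g_jkg_j^{-1}$. Therefore
\[
\norm k_{\Omega\times B_{5/2}}\leq e^{C\tau m}\max_j\norm{g_jkg_j^{-1}}_{g_j\Omega\times B_1}.
\]
Apply this to $k=u\kappa(u)^{-1}$, and put $u_j=g_jug_j^{-1}$. Conjugation by $g_j$ preserves products of commutators,
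and $g_j\Omega$ has the same measure as $\Omega$. So Lemma \ref{le:const} gives
\[
\norm{c(u)}'\leq e^{C\tau m}\max_j\norm{c(u_j)}+o(\delta).
\]
Since $\alpha(a)$ contracts $U^\lambda$, we have $\abs{u_j^N}\leq1$ for some integer $N\geq e^{\theta m}$. By additivity,
$\norm{c(u_j)}\leq C_0e^{-\theta m}\delta+o(\delta)$. Hence
\[
\limsup_{n\to\infty}\ \sup_u\ \norm{c(u)}'/\delta\leq C_0\,e^{(C\tau-\theta)m}.
\]
Take $\tau<\theta/C$ and let $m\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{po:flat}}
Fix $n$ so large that $\delta=0$. By continuity, short relators fix $\Omega\times B_1$ pointwise.

We say that \emph{small relators are trivial at} $y\in Y$ if for each $m$ there is a neighborhood of $y$ that is fixed
pointwise by all relators with at most $m$ letters, provided the letters are close enough to $e$. The set of such $y$ is
$Z$-invariant. It contains the points over the interior of $\Omega\times B_1$. Indeed, if $u_1\cdots u_m$ is such a
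relator and $x_i=\bar u_1\cdots\bar u_i$, then it is the product of the short relators $s(x_{i-1})u_is(x_i)^{-1}$.

Let $y\in Y$ be arbitrary. Move it by $Z$ to a point $(g,e)$, and then apply Lemma \ref{le:return}. The word $w$ in that
lemma commutes with $K_\lambda$, and $Z$ preserves $K_\lambda$. So the small relators in $K_\lambda$ are trivial at $y$.
This holds for all $\lambda$ and $y$, and hence uniformly on compact sets.

By Lemma \ref{le:central}, small relators now commute with letters close to $e$, as transformations of any given compact
set. Subdivide the letters of $w$, and follow the resulting compact path from $(g,e)$. It follows that all small relators
are trivial at every point of $Y$.

Let $k_t$ be a continuous family of relators with a fixed number of letters, and let $y\in Y$. The paths in $Y$ traced by
the $k_t$ from $y$ stay in a compact set. For $t'$ close to $t$, subdivide the two paths and join corresponding vertices
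by words $s(x)$. This cuts the region between them into small relators with at most $2m_0+2$ letters, based near that
compact set. So $k_ty$ is locally constant in $t$.

Every relator is joined to $1$ by such a family. To see this, subdivide it into letters $u_i$ close to $e$, and deform each
$u_i$ to $s'(\bar u_i)$ through the words $s'(\bar u_i^{\,t})u_i^{1-t}$. Then contract the loop in $\hat G$ and apply $s'$ to
the increments. Thus all relators act trivially.

It follows that $\sigma(\bar w)=H_w(e)e$ is a well-defined function on $\hat G$ with $\GG$-invariant graph. It is continuous,
by means of $s'$. The maps $\Phi(g,p)$ are now continuous in $(g,p)$. Since $\delta=0$, \eqref{eq:mono} gives
$\Phi(\gamma,e)=\Phi(e,e)=\id$ on $B_1$ for the generators $\gamma$ of $\hat\Gamma$. So $\sigma(\gamma)=e$. Two functions with
invariant graphs that agree at one point are equal. Hence $\sigma(g\gamma)=\sigma(g)$ for all $g$, and $\sigma$ descends to
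$X$. \qed

\section{Construction and regularity of the conjugacy}

Let $\sigma$ be as in Proposition \ref{po:flat}. On each fixed compact set $\abs\sigma=o(1)$. Define
\[
h(g)=h_0(\sigma(g)g).
\]
This map is continuous and commutes with $\Gamma$. By Proposition \ref{po:fol}, it maps $U_\Theta g$ homeomorphically onto
$W_\Theta(h(g))$.

\begin{lemma}\label{le:conj}
For large $n$, $h$ is a homeomorphism of $G$, and $d(h^{-1}(g),g)\leq o(1)(1+d(g\Gamma,x_0))$. Moreover
$\beta(a)h(g)=h(\rho(a)g)$, for a continuous homomorphism $\rho$ that tends to $\alpha$ on compact sets.
\end{lemma}

\begin{proof}
The actions of $Z$ and $A$ on $Y$ permute the invariant sections. Explicitly,
$(\zeta\sigma)(g)=\sigma(\zeta^{-1}g)\zeta^{-1}$. The maps $G\to G$ associated with $\zeta\sigma$ and $\hat a\sigma$ are
\[
g\mapsto h(\zeta^{-1}g)\qquad\text{and}\qquad g\mapsto\beta(a)h(\alpha(a)^{-1}g).
\]
For $g\Gamma\in\Omega$, the continuous map $\zeta\mapsto(\zeta\sigma)(g)$ is $o(1)$-close to inversion on $B_1$. By Brouwer's
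theorem, we obtain:
\begin{equation}\label{eq:brouwer}
\parbox{0.85\textwidth}{Each point $(g,z)$ with $g\Gamma\in\Omega$ and $\abs z=o(1)$ lies on a section $\zeta\sigma$ with
$\abs\zeta=o(1)$.}
\end{equation}
In particular, for $a$ in the generating set, $\hat a\sigma=\zeta_a\sigma$ with $\abs{\zeta_a}=o(1)$. This gives the conjugacy
equation, with $\rho(a)=\zeta_a^{-1}\alpha(a)$.

Suppose $h(g)=h(g')$. Since $h_0$ is injective, $g'=\zeta^{-1}g$ for some $\zeta\in Z$. Then $\sigma$ and $\zeta\sigma$ agree at
$g$, so $\zeta$ belongs to the stabilizer of $\sigma$. Let $\zeta$ be any element of this stabilizer. As $\Omega$ has measure
greater than $\frac12$, there is $g_1$ with both $g_1\Gamma$ and $\zeta^{-1}g_1\Gamma$ in $\Omega$. From
$\sigma(g_1)=\sigma(\zeta^{-1}g_1)\zeta^{-1}$ we get $\abs\zeta=o(1)$. A Lie group has no small subgroups, so the stabilizer is
trivial. Thus $h$ is injective.

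Let $y=h_0(g)$ be any point of $G$. By Lemma \ref{le:return} and \eqref{eq:brouwer}, the point $(g,e)$ lies on a section
$\zeta\sigma$ with $\abs\zeta\leq o(1)(1+d(g\Gamma,x_0))$. So $y=h(\zeta^{-1}g)$. This proves surjectivity and the estimate. By
invariance of domain $h$ is a homeomorphism. Finally, $\rho(a)=h^{-1}\beta(a)h$ is a continuous homomorphism.
\end{proof}

\begin{lemma}\label{le:smooth}
For large $n$, $h$ is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
Fix $\lambda$, and let $C_\pm$ be the chambers with $\Theta_{C_\pm}=\{\lambda\}\cup\Psi_\pm$. Choose $a_\pm\in A\cap C_\pm$ so
close in direction to $\ker\lambda$ that $\abs{\chi(a_\pm)}$ is smaller for each weight in $\lambda$ than for each weight in
$\Psi_\pm$. Call the coordinates of the first kind \emph{slow}.

In the normal forms \eqref{eq:NF} on $W_{\Theta_{C_\pm}}$, a sub-resonant map transforms the slow coordinates among themselves.
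The slow coordinates are constant on the leaves of $W_{\Psi_\pm}$, since these leaves are contracted faster. Their restrictions
to the leaves of $W_\lambda$ put $\beta(a_\pm)$ in sub-resonant form.

The degrees defined by $a_+$ and $a_-$ on $E_\lambda$ are proportional. So by uniqueness both restrictions agree, up to
sub-resonant maps, with one family $N_y$ of normal forms on $W_\lambda$. Let $\mathcal P$ be the space of polynomials on a leaf of
$W_\lambda$ whose degree is at most the largest degree of a coordinate. It depends only on the leaf. Each of its elements extends
to the surrounding leaf of $W_{\Theta_{C_\pm}}$ as a polynomial in the slow coordinates. The restriction of this extension to any
other leaf of $W_\lambda$ again belongs to $\mathcal P$.

For $g\in G$ consider the finite-dimensional space of continuous functions on $U^\lambda$ given by
\[
\mathcal F(g)=\{u\mapsto\phi(h(ug)):\ \phi\in\mathcal P\}.
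\]
If $v\in U_{\Psi_\pm}$, then $uvg=(uvu^{-1})ug$. So $h(uvg)$ and $h(ug)$ lie on the same leaf of $W_{\Psi_\pm}$, and
$\mathcal F(vg)=\mathcal F(g)$. Thus $\mathcal F(g)$ is constant on the dense set $R_\lambda\Gamma$. By continuity of the normal
forms, it is one fixed space $\mathcal F$ for all $g$.

For $u_0\in U^\lambda$, the space $\mathcal F(u_0g)$ is the right translate of $\mathcal F(g)$ by $u_0$. So $\mathcal F$ is
translation invariant. Being finite-dimensional, it consists of smooth functions.

The components of $u\mapsto N_{h(g)}(h(ug))$ lie in $\mathcal F$ and depend continuously on $g$. Hence $h$ is smooth along
$U^\lambda$-cosets, and all its derivatives along them are continuous on $G$. The rank of this map at $u$ is the dimension of the
span of the differentials of $\mathcal F$ at $u$. This is independent of $u$, by translation invariance. An injective map of
constant rank is an immersion, so $h$ maps $U^\lambda g$ diffeomorphically onto $W_\lambda(h(g))$.

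We now use the theorem of Katok and Spatzier \cite[Theorem 2.1]{KS94}. Suppose that smooth plane fields generate the tangent
bundle under brackets, with brackets of each length spanning spaces of constant dimension. Then a function is $C^\infty$ if its
derivatives of all orders along each of these fields are continuous. Since the $\fg^\lambda$ generate $\fg$, the map $h$ is
$C^\infty$.

The derivative $Dh$ maps each $\fg^\lambda$ isomorphically onto $E_\lambda$, and maps $\fz$ into $TF$. The graph of
$g\mapsto\sigma(zg)z$ is $\GG$-invariant for every $z\in Z$, so
\[
\sigma(zug)z=H_u(g)\big(\sigma(zg)z\big)\qquad\text{for each letter }u .
\]
Therefore $Dh|_\fz$ has the same rank at $ug$ as at $g$, and this rank is constant on $G$. It is maximal at some point, by Sard's
theorem. So $Dh$ is invertible everywhere.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:2} and Proposition \ref{po:sharp}}

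\emph{Proof of Theorem \ref{th:1}}: If the theorem failed for some $M$ and $\eta$, there would be a sequence of counterexamples
$\beta_n$ with $\epsilon_n\to0$. This contradicts Lemmas \ref{le:conj} and \ref{le:smooth}. \qed

\medskip
For the next proof we need an elementary fact. A translation $t$ that has a nonzero weight on each simple factor is mixing on $X$,
by the Howe--Moore theorem.

\begin{lemma}\label{le:linear}
Let $t\in G$ be mixing on $X$.
\begin{enumerate}
\item A continuous map $\phi$ from $X$ to a finite-dimensional vector space, with $\phi(tx)=B\phi(x)$ for an invertible linear map
$B$, is constant.
\item A diffeomorphism $\psi$ of $G$ that commutes with $t$ and with $\Gamma$ is a left translation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Poincar\'e recurrence, $\phi$ takes values in the subspace on which $B$ generates a relatively compact group. So its
components are sums of eigenfunctions of $t$, and these are constant.

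(2) By (1), $D\psi$ is constant in the right-invariant frame. Hence $\psi(g)=\vartheta(g)g_1$, for an automorphism $\vartheta$ and
some $g_1\in G$. Commutation with $\Gamma$ gives $\vartheta(\gamma)=g_1\gamma g_1^{-1}$ for $\gamma\in\Gamma$. By Borel density the
same holds on $G$, so $\psi(g)=g_1g$.
\end{proof}

\emph{Proof of Theorem \ref{th:2}}: In each case the conjugacy $h$ given by Theorem \ref{th:1} is close to the identity on a large
compact set. So if $h^{-1}\beta(l)h$ is a translation and $l$ lies in a fixed compact set, this translation is close to $\alpha(l)$.

(1) Apply Theorem \ref{th:1} to the maximal split subgroup $A$, and replace $\beta$ by $h^{-1}\beta h$. Then $\beta(a)=\rho(a)$ is a
mixing translation for some $a\in A$. The vector fields that generate $\beta$ define a map
$\phi:X\to\operatorname{Hom}(\mathfrak l,\fg)$, with
\[
\phi(\rho(a)x)=\Ad\rho(a)\circ\phi(x)\circ\Ad(a)^{-1}.
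\]
By Lemma \ref{le:linear}(1), $\phi$ is constant. So $\beta$ is the translation action of a homomorphism $L\to G$ close to $\alpha$.
Since $L$ is semisimple, this homomorphism is conjugate to $\alpha$ by an element close to $e$.

(2) We induce to $L$. Choose $0\leq\varphi\in C_c^\infty(L)$ with $\sum_{\gamma\in\Lambda}\varphi(l\gamma)=1$ for all $l$. For $l$ in a
fixed large compact set and $g\in G$, let $J_l(g)$ be the unique point $q$ near $g$ such that
\[
\sum_{\gamma\in\Lambda}\varphi(l\gamma)\log\big(\alpha(\gamma)\,\beta(\gamma)^{-1}(g)\,q^{-1}\big)=0 .
\]
This mean commutes with left and right translations. Hence $J_l$ commutes with $\Gamma$, and
$J_{l\gamma}\circ\beta(\gamma)^{-1}=\alpha(\gamma)^{-1}\circ J_l$. We use this identity to define $J_l$ for all $l$. For $l$ in a compact
set, $J_l$ is uniformly $C^1$-close to the identity and has bounded derivatives, jointly in $(l,g)$.

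The suspension of $\beta$ is the quotient of $L\times X$ by $(l,x)\sim(l\gamma,\beta(\gamma)^{-1}x)$. The map
$(l,x)\mapsto(l\Lambda,\alpha(l)J_l(x))$ identifies it with $L/\Lambda\times X$. Since $L/\Lambda$ is compact, the $L$-action on the
suspension becomes a small perturbation $\beta'$ of the translation action $\alpha'(l)=(l,\alpha(l))$ on
$(L\times G)/(\Lambda\times\Gamma)$. The action $\alpha'$ satisfies the hypotheses of part (1). So there is a smooth conjugacy
$h=(h_1,h_2)$ from $\alpha'$ to $\beta'$, close to the identity on a large compact set.

Both actions cover left translation on $L$. So the function $\xi(l,g)=h_1(l,g)l^{-1}$ is defined on the quotient and satisfies
$\xi\circ\alpha'(l')=l'\xi\,l'^{-1}$. By Lemma \ref{le:linear}(1), $\Ad\xi$ is constant, and it commutes with $\Ad L$. Thus $\xi$ is
central. It is close to $e$ at some point, so $\xi=e$. Therefore $h$ preserves the fiber over $e\Lambda$. On this fiber it conjugates
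$\alpha|_\Lambda$ to $J_e\beta J_e^{-1}$.

(3) For each pair $I\subset\{1,\dots,n\}$, let $\Lambda_I$ be the corresponding block $SL(2,\ZZ)$, and fix a hyperbolic element
$a_I\in\Lambda_I$. Theorem \ref{th:1} applies to the group generated by $a_{\{1,2\}}$ and $a_{\{3,4\}}$. After conjugating, we may
assume that $\beta(a_{\{1,2\}})$ is a translation.

Whenever $\beta(a_I)$ is a translation, it is close to $\alpha(a_I)$ and hence mixing. By Lemma \ref{le:linear}(2), $\beta(\Lambda_{I'})$
then consists of translations for each pair $I'$ disjoint from $I$. For $n\geq5$, any two pairs are joined by a chain in which
consecutive pairs are disjoint. The blocks generate $SL(n,\ZZ)$, so $\beta$ is the translation action of a homomorphism close to
$\alpha|_\Lambda$. Since $H^1(SL(n,\ZZ),\fg)=0$ \cite{Mar}, this homomorphism is conjugate to $\alpha|_\Lambda$ by Weil's theorem
\cite{Weil}. \qed

\medskip
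\emph{Proof of Proposition \ref{po:sharp}}: Choose a regular element $a$, and write $\alpha(a)=\exp T$. Convolving $d(\cdot,x_0)$ with
a bump function on $G$ gives a smooth unbounded function $\varphi\geq0$ on $X$ whose derivatives of each positive order are bounded.
For small $t>0$ the map $\psi(x)=\exp(t\varphi(x)T)x$ is a diffeomorphism. Put $\beta=\psi^{-1}\alpha\psi$. Then
$\beta(a')x=\exp(\tau T)\alpha(a')x$, where $\tau$ solves
\[
\tau=t\big(\varphi(x)-\varphi(\exp(\tau T)\alpha(a')x)\big).
\]
Only differences and derivatives of $\varphi$ enter this equation. So $\tau=O(t)$ in every uniform $C^r$ norm, for $a'$ in the
generating set.

On $G$ we have
\[
\beta(a)^m(g)=\exp\big((m+\tau_m(g))T\big)g,\qquad \tau_m(g)=t\big(\varphi(g)-\varphi(\beta(a)^mg)\big).
\]
Suppose that $\beta(a)h=h\rho(a)$, with $h$ at bounded distance from the identity. Then
$\exp((m+\tau_m(g))T)=v\rho(a)^mv'$, where $v$ and $v'$ lie in a fixed compact set. Compare the displacements of a base point in the
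symmetric space of $G$. We find that $\abs{m+\tau_m(g)}$ is independent of $g$, up to an error that is bounded uniformly in $m$.

However, $\beta(a)$ is topologically mixing. Let $D$ be arbitrary. For all large $m$, the map $\beta(a)^m$ sends one point of the unit
ball about $x_0$ back to this ball, and sends another point of it to a point where $\varphi$ is within $1$ of $D$. The corresponding
values of $\abs{m+\tau_m}$ differ by $tD-O(1)$. For large $D$ this is a contradiction. \qed

\end{document}
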